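\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\kb}{\overline{k}}
\newcommand{\solv}{\mathrm{solv}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
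\DeclareMathOperator{\OG}{OG}
\DeclareMathOperator{\SL}{SL}

\title{Fano threefolds by radicals: solvable points and parametrizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A point on a variety is solvable if its coordinates can be written in radicals over the ground field. By work of P\'al, geometrically rational surfaces always have such points, while curves of genus $6$, $8$ or $10$ need not. Whether every rationally connected variety has a solvable point is unknown. In this paper we settle the question for smooth Fano threefolds over any field of characteristic zero. We show that every such threefold can be parametrized over its field of definition using only square roots and cube roots, so that its solvable points are Zariski dense. The main cases are the prime Fano threefolds of genus at least six. When the genus factors as $rs$, we cover a projective bundle over the threefold by curves of genus $s-1$. In genus seven we produce dense quadratic points from the geometry of spinors. We also reduce the problem for all rationally connected threefolds to terminal Fano threefolds with between five and fifteen non-Gorenstein points.
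\end{abstract}

\maketitle

\section{Introduction}

At the first International Congress, Enriques asked which equations in several unknowns can be solved by radicals \cite{Enr}. The theorem of Abel and Ruffini does not decide this, since with several unknowns we are free to impose auxiliary conditions, and a good choice of conditions may leave an equation with a much smaller Galois group. Over the complex numbers the problem is one of parametrization, and in this form it was taken up for curves by Zariski \cite{Zar}. Over a field $k$ which is not closed, it is already difficult to find a single \emph{solvable point}, that is, a point defined over a solvable Galois extension of $k$.

P\'al proved that curves of genus $0$, $2$, $3$ and $4$, and geometrically rational surfaces, have solvable points over any field. He also constructed curves without solvable points in genus $6$, $8$, $10$ and in all large genera \cite{Pal}. The natural class to consider in higher dimensions is that of rationally connected varieties, and to our knowledge it is open whether these always have solvable points. For the variety of Borel subgroups of a group of type $E_8$, for instance, this is a question of Tits (see \cite{CGR}).

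In this paper we treat the basic class in dimension three, the smooth Fano threefolds. The hard cases are the prime Fano threefolds $X_{2g-2}\subset\PP^{g+1}$ of genus $g\ge 6$. Cutting such a threefold down by hyperplanes produces a curve of genus $g$, which puts us in the range of P\'al's counterexamples. We show that the threefolds nevertheless have solvable points, and indeed parametrizations by radicals.

\begin{introtheorem}[As Theorem~\ref{thm:main}]
Let $X$ be a smooth Fano threefold over a field $k$ of characteristic zero. Then $k(X)$ embeds over $k$ in a field obtained from a rational function field $k(t_1,\dots,t_n)$ by successively adjoining square roots and cube roots. In particular the solvable points of $X$ are Zariski dense.
\end{introtheorem}

For prime Fano threefolds, the parametrizations come from the following geometry.
\begin{center}
\footnotesize
\begin{tabular}{c c | l l | c}
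genus & degree & auxiliary family & what it produces & ref\\
\hline
$2,3,4$ & $2,4,6$ & linear sections of $X$ & curves of genus $2,3,4$ & \S\ref{sub:low}\\
$5$ & $8$ & planes in a quadric containing $X$ & sets of four points & \S\ref{sub:five}\\
$6$ & $10$ & linear sections of a $\PP^1$-bundle & curves of genus $2$ & \S\ref{sub:composite}\\
$7$ & $12$ & quadrics in the spinor tenfold & pairs of points & \S\ref{sub:seven}\\
$8$ & $14$ & linear sections of a $\PP^1$-bundle & curves of genus $3$ & \S\ref{sub:composite}\\
$9$ & $16$ & linear sections of a $\PP^2$-bundle & curves of genus $2$ & \S\ref{sub:composite}\\
$10$ & $18$ & linear sections of a $\PP^1$-bundle & curves of genus $4$ & \S\ref{sub:composite}\\
$12$ & $22$ & linear sections of a $\PP^2$-bundle & curves of genus $3$ & \S\ref{sub:composite}
\end{tabular}
\end{center}
Neither square roots nor cube roots can be dispensed with (Remark~\ref{rmk:sharp}). The same conclusion, with arbitrary radicals, follows for Fano manifolds of any dimension $n$ and index at least $n-2$ (Corollary~\ref{cor:coindex}).

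We do not settle the problem for all rationally connected threefolds, but we narrow down where a counterexample could be.

\begin{introtheorem}[As Theorem~\ref{thm:rc}]
Let $X$ be a smooth projective rationally connected threefold over a field $k$ of characteristic zero. If $X$ is birational to a Gorenstein terminal Fano threefold, then $X$ has a solvable point. In general, either $X$ has a solvable point, or after a solvable extension it is birational to a terminal Fano threefold with between $5$ and $15$ non-Gorenstein geometric points, each of index at most $4$.
\end{introtheorem}

Since the ground field is arbitrary, we can apply these results to twisted forms of a threefold with symmetry, and obtain:

\begin{corollary}[See Section~\ref{sec:resolvents}]
Let $G$ be a finite group acting faithfully on a smooth complex Fano threefold. Then every $G$-extension of a field containing $\CC$ reduces to three parameters after adjoining square roots and cube roots. For $G=\SL_2(\mathbb{F}_8)$ a single square root is enough.
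\end{corollary}

\subsection*{Related work}
The closest earlier results are those of P\'al recalled above. Solvable points on varieties cut out by few equations of low degree are studied by Wooley \cite{Woo} and by G\'omez-Gonz\'ales and Wolfson \cite{GW}. Our argument in genus five is an instance of the classical method of linear subspaces used there. For parametrizations by radicals over closed fields, see \cite{SSV,SSS}.

Kuznetsov and Prokhorov \cite{KP} give criteria for the rationality and unirationality of geometrically rational Fano threefolds over non-closed fields. For prime Fano threefolds these take the existence of a point as an input, and our results supply such a point over a solvable extension. The reduction in Section~\ref{sec:rc} follows the one made by Pieropan for $C_1$ fields \cite{Pie}. The vector bundles and the spinor model that we use are due to Mukai \cite{Muk89,Muk95}, with complete proofs by Bayer, Kuznetsov and Macr\`i \cite{BKM,BKM2}. In genus eight, the projective bundle of \S\ref{sub:composite} is the known resolution of the Palatini quartic (see \cite{Kuz04}).

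\subsection{Overview}
In Section~\ref{sec:radicals} we define parametrizations by radicals, record their formal properties, and treat curves and surfaces. In Section~\ref{sec:reduction} we reduce the main theorem to prime Fano threefolds, which we handle genus by genus in Section~\ref{sec:prime}. Singular Fano threefolds and rationally connected threefolds are the subject of Section~\ref{sec:rc}. We conclude in Section~\ref{sec:resolvents} with the application to finite groups.

\subsection{Notation and conventions}
All fields have characteristic zero. We write $\kb$ for an algebraic closure of $k$, and $\Xb$ for the base change of $X$ to $\kb$.

\textbf{Fano varieties:} A Fano variety is projective and geometrically integral, and it is smooth unless we call it terminal. Its \emph{index} is the largest $i$ such that $-K_X=iH$ in $\Pic\Xb$, and $\rho$ denotes the rank of $\Pic\Xb$. A Fano threefold is \emph{prime} if $\rho=i=1$, and its \emph{genus} $g$ is then defined by $(-K_X)^3=2g-2$. Rational connectedness is always meant geometrically.

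\textbf{Closures:} For a field $F$ we denote by $F^c$ the smallest subfield of $\overline{F}$ which contains $F$ and contains all square roots and all cube roots of its elements. We say that $F$ is \emph{$(2,3)$-closed} if $F=F^c$. The field $F^c$ is contained in the maximal solvable extension $F^{\solv}$.

\section{Parametrizations by radicals}\label{sec:radicals}

\subsection{Definitions and basic properties}

\begin{definition}
A finitely generated extension $E/k$ is \emph{$(2,3)$-unirational} if $E$ embeds over $k$ in $k(t_1,\dots,t_n)^c$ for some $n$. An integral $k$-variety is $(2,3)$-unirational if its function field is. Replacing $(-)^c$ with $(-)^{\solv}$, we obtain the weaker notion of \emph{solvably unirational}.
\end{definition}

The next two lemmas hold for solvable unirationality as well, with the same proofs.

\begin{lemma}\label{lem:formal}
Let $k\subset F\subset E$ be finitely generated extensions.
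\begin{enumerate}
\item If $E/k$ is purely transcendental, or of degree at most $4$, then it is $(2,3)$-unirational.
\item If $E/k$ is $(2,3)$-unirational, then so is $F/k$.
\item If $F/k$ and $E/F$ are $(2,3)$-unirational, then so is $E/k$.
\item If $X$ is geometrically integral and $X_{k^c}$ is $(2,3)$-unirational over $k^c$, then $X$ is $(2,3)$-unirational over $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first point follows from the formulas of Cardano and Ferrari, and the second is clear. For the third, suppose that $F\subset k(\mathbf t)^c$ and $E\subset F(\mathbf s)^c$, for disjoint sets of variables $\mathbf t$ and $\mathbf s$. The inclusion $F(\mathbf s)\subset k(\mathbf t,\mathbf s)^c$ extends to $F(\mathbf s)^c$, because its target is $(2,3)$-closed. The last point holds because $k(X)\subset k^c(X)$ and $k^c(\mathbf t)^c=k(\mathbf t)^c$.
\end{proof}

In geometric terms, a variety is $(2,3)$-unirational as soon as it is dominated by a family whose base and generic fiber are $(2,3)$-unirational. Moreover we may assume that the ground field is $(2,3)$-closed when proving this property.

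\begin{lemma}\label{lem:dense}
If $X$ is $(2,3)$-unirational over $k$, then $X(k^c)$ is Zariski dense in $X$.
\end{lemma}
\begin{proof}
Let $U\subset X$ be open and nonempty. The field $k(X)$ lies in a finite tower of simple radical extensions of $k(t_1,\dots,t_n)$. We spread this out to a tower of finite \'etale covers $Y_m\to\dots\to Y_0$, where $Y_0\subset\mathbb{A}^n$ is a dense open subset and each $Y_{j}$ is closed in the scheme of square roots or cube roots of a unit on $Y_{j-1}$. After shrinking $Y_0$ there is a morphism $Y_m\to U$. Since $k$ is infinite, $Y_0$ has a $k$-point, and this lifts to a $k^c$-point of $Y_m$.
\end{proof}

\subsection{Descent to $(2,3)$-closed fields}
A $(2,3)$-closed field $K$ has no extension of degree $2$, $3$ or $4$. Hence every nondegenerate quadratic form over $K$ is split, and every class in $\Br K$ of index at most $4$ is trivial. We will need two further consequences.

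\begin{lemma}\label{lem:pic}
Let $X$ be a Fano variety over a $(2,3)$-closed field $K$. Suppose that $\rho\le4$, or that $\rho=5$ and $\Pic X$ has rank at least two. Then the absolute Galois group of $K$ acts trivially on $\Pic\Xb$.
\end{lemma}
\begin{proof}
The group $\Pic\Xb$ is free of rank $\rho$, and the Galois group acts on it through a finite quotient $\Gamma$, which we take to act faithfully. Write $\Pic\Xb\otimes\QQ=\QQ K_X\oplus W$ as representations of $\Gamma$. If $\Gamma$ had an element of prime order $p\ge5$, then $p-1\le\dim W\le4$. We would then have $p=\rho=5$, and this element would fix no nonzero vector in $W$, contrary to our assumption.

Therefore $|\Gamma|=2^a3^b$, and $\Gamma$ is solvable by Burnside's theorem. If $\Gamma$ were nontrivial, $K$ would have an extension of degree $2$ or $3$.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $X$ be a Fano variety over a $(2,3)$-closed field $K$, and let $\cE$ be a simple vector bundle of rank $r$ on $\Xb$ whose isomorphism class is Galois invariant. Suppose that $(\det\cE)^{\otimes e}\cong\omega_{\Xb}^{-1}$ and that $m=h^0(\cE)$ is positive. If every divisor of $m$ whose prime factors all divide $er$ is at most $4$, then $\cE$ is defined over $K$.
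\end{lemma}
\begin{proof}
Choose isomorphisms $\sigma^*\cE\to\cE$ for $\sigma$ in the Galois group of a sufficiently large finite extension of $K$. As $\cE$ is simple, they satisfy the cocycle condition up to scalars. These scalars define a class $\alpha\in\Br K$, which vanishes if and only if $\cE$ descends.

The class attached in the same way to $(\det\cE)^{\otimes e}$ is $er\alpha$, and it vanishes because $\omega_X$ is defined over $K$. The space $H^0(\cE)$ carries a semilinear Galois action twisted by $\alpha$, so the index of $\alpha$ divides $m$. Since period and index have the same prime factors, the index of $\alpha$ is at most $4$, and hence $\alpha=0$.
\end{proof}

\subsection{Curves and surfaces}
The existence of solvable points in the cases below is due to P\'al \cite{Pal}. We include the short arguments, since we need parametrizations.

\begin{lemma}\label{lem:degree}
Let $Y$ be a projective geometrically integral variety of dimension $n$, with a globally generated line bundle $L$ such that $1\le (L^n)\le4$. Then $Y$ is $(2,3)$-unirational.
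\end{lemma}
\begin{proof}
A general set of $n+1$ sections of $L$ has no common zero, and defines a surjective morphism $Y\to\PP^n$ of degree $(L^n)$.
\end{proof}

\begin{proposition}\label{prop:curves}
A smooth projective geometrically connected curve of genus $0$, $2$, $3$ or $4$ is $(2,3)$-unirational.
\end{proposition}
\begin{proof}
We may assume that the ground field is $(2,3)$-closed. In genus $0$ we apply Lemma~\ref{lem:degree} to the anticanonical bundle, and in genus $2$ and $3$ to the canonical bundle. A hyperelliptic curve of genus $4$ is a double cover of a curve of genus $0$. Any other curve of genus $4$ lies on a unique quadric in its canonical embedding. In suitable coordinates this quadric is $xy=zw$ or $xy=z^2$, and then the function $x/z$ has degree $3$ on the curve.
\end{proof}

\begin{corollary}\label{cor:sections}
Let $Y$ be a smooth projective geometrically connected variety of dimension $n\ge2$, and let $L$ be a globally generated line bundle with $\omega_Y\cong L^{-(n-2)}$ and $(L^n)\in\{2,4,6\}$. Then $Y$ is $(2,3)$-unirational.
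\end{corollary}
\begin{proof}
Consider the incidence variety
\[
\mathcal C=\{(y,D_1,\dots,D_{n-1})\in Y\times|L|^{n-1}\mid y\in D_1\cap\dots\cap D_{n-1}\},
\]
which is integral and dominates $Y$. Since $L$ is big, Bertini's theorems show that the generic fiber of $\mathcal C\to|L|^{n-1}$ is a smooth geometrically connected curve. By adjunction its canonical bundle is the restriction of $L$, so its genus is $1+(L^n)/2\in\{2,3,4\}$. The base is rational, and we conclude by Proposition~\ref{prop:curves} and Lemma~\ref{lem:formal}.
\end{proof}

\begin{proposition}\label{prop:surfaces}
A geometrically rational surface is $(2,3)$-unirational.
\end{proposition}
\begin{proof}
We may assume that the ground field is $(2,3)$-closed, and that the surface $S$ is smooth, projective and minimal. By \cite{Isk}, either $S$ is a conic bundle over a curve of genus zero, or it is a del Pezzo surface with $\Pic S$ of rank one. The first case follows from Proposition~\ref{prop:curves}.

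In the second case let $d=K_S^2$. For $d=1$ we apply Lemma~\ref{lem:degree} to $-2K_S$, and for $2\le d\le4$ we apply it to $-K_S$. For $d=5$ the surface is rational, by the theorem of Enriques and Swinnerton-Dyer \cite{SD}. For $d\ge6$ we have $\rho=10-d\le4$, so Lemma~\ref{lem:pic} gives $\rho=1$. Thus $S$ is a Severi--Brauer surface. Its Brauer class has index dividing $3$, and so $S\cong\PP^2$.
\end{proof}

\section{Reduction to prime Fano threefolds}\label{sec:reduction}

We can now state the main result in the language above.

\begin{theorem}\label{thm:main}
Every smooth Fano threefold over a field $k$ of characteristic zero is $(2,3)$-unirational. In particular its $k^c$-points are Zariski dense.
\end{theorem}

The second claim follows from the first by Lemma~\ref{lem:dense}. In this section we deduce the first claim from the case of prime Fano threefolds. By Lemma~\ref{lem:formal}, we may and do assume throughout the section that $k$ is $(2,3)$-closed.

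\subsection{Higher Picard rank}
We use the following parts of the classification.

\begin{theorem}[\cite{MM}, \cite{Pro13}]\label{thm:MM}
Let $X$ be a Fano threefold with $\rho\ge2$.
\begin{enumerate}
\item Either $\Xb$ is the blowup of a Fano threefold along a smooth curve, or it is a conic bundle over $\PP^2$ or $\PP^1\times\PP^1$.
\item If $\rho\ge6$, then $\Xb\cong\PP^1\times S$ for a del Pezzo surface $S$ of degree at most $5$.
\item If $\Pic X$ has rank one, then $\rho\le4$.
\end{enumerate}
\end{theorem}

The first two statements are due to Mori and Mukai, and the third to Prokhorov.

\begin{proposition}
If Theorem~\ref{thm:main} holds when $\rho=1$, then it holds in general.
\end{proposition}
\begin{proof}
Observe first that the contraction of a Galois-stable face of the Mori cone of $\Xb$ is defined over $k$. Indeed, the sum of the conjugates of a supporting divisor is a supporting divisor defined over $k$, and the contraction is given by its large multiples.

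Suppose that $2\le\rho\le5$. By Theorem~\ref{thm:MM}(3) and Lemma~\ref{lem:pic}, the Galois action on $\Pic\Xb$ is trivial, so the morphism in Theorem~\ref{thm:MM}(1) is defined over $k$. If it is a blowup, then $X$ is birational to a Fano threefold with smaller $\rho$, and we conclude by induction. If it is a conic bundle, then its base is geometrically rational and its generic fiber has genus zero, so Propositions~\ref{prop:curves} and~\ref{prop:surfaces} apply.

Suppose now that $\rho\ge6$. The extremal rays of $\PP^1\times S$ are spanned by $\PP^1\times\{\mathrm{pt}\}$ and by the $(-1)$-curves of $S$. The first is the only one whose curves cover $\Xb$, so it is Galois stable. Its contraction again presents $X$ as a conic bundle over a geometrically rational surface.
\end{proof}

\subsection{Higher index}

\begin{proposition}\label{prop:index}
Theorem~\ref{thm:main} holds when $\rho=1$ and the index $i$ is at least $2$.
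\end{proposition}
\begin{proof}
Write $-K_X=iH$ on $\Xb$. We have $h^0(H)=4$ if $i=4$, and $h^0(H)=5$ if $i=3$. If $i=2$, then $h^0(H)=H^3+2$ with $1\le H^3\le5$. In every case a general member of $|H|$ is a smooth del Pezzo surface \cite[Chapters 2 and 3]{IP}.

By Lemma~\ref{lem:descent}, with $r=1$ and $e=i$, the line bundle $H$ is defined over $k$. A general pencil in $|H|$ then exhibits $k(X)$ as the function field of a del Pezzo surface over $k(t)$, and we apply Proposition~\ref{prop:surfaces} over $k(t)$.
\end{proof}

\section{Prime Fano threefolds}\label{sec:prime}

In this section we finish the proof of Theorem~\ref{thm:main}. Let $X$ be a prime Fano threefold of genus $g$. By Iskovskikh's classification \cite[Chapter 4]{IP}, we have $2\le g\le 10$ or $g=12$, the bundle $-K_X$ is globally generated, and it embeds $X$ in $\PP^{g+1}$ when $g\ge4$. The field $k$ is assumed to be $(2,3)$-closed until \S\ref{sub:seven}, where it is arbitrary.

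\subsection{Genus two, three and four}\label{sub:low}
Here $(-K_X)^3\in\{2,4,6\}$, and Corollary~\ref{cor:sections} applies with $L=-K_X$.

\subsection{Genus five}\label{sub:five}
In this case $X\subset\PP^6$ is a complete intersection of three quadrics. A general quadric $Q$ containing $X$ is smooth, by Bertini's theorem away from $X$ and by the smoothness of $X$ along it. Since $Q$ is split, the six-dimensional variety $\OG(3,7)$ of planes in $Q$ is rational over $k$.

The incidence variety $\{(x,\Pi)\in X\times\OG(3,7)\mid x\in\Pi\}$ is a bundle of quadric threefolds over $X$, so it is integral of dimension six. By Kleiman transversality, a general plane $\Pi\subset Q$ meets $X$ in finitely many points, namely the four points in which two conics meet. The incidence variety therefore has degree $4$ over $\OG(3,7)$, and $X$ is $(2,3)$-unirational by Lemma~\ref{lem:formal}.

\subsection{Genus six, eight, nine, ten and twelve}\label{sub:composite}
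In these cases we factor $g=rs$ with
\[
(r,s)=(2,3),\ (2,4),\ (3,3),\ (2,5),\ (3,4),
\]
respectively. Such a factorization gives a distinguished vector bundle on $\Xb$.

\begin{theorem}[\cite{Muk89}, \cite{BKM}]\label{thm:bundle}
Up to isomorphism there is a unique stable vector bundle $\cU$ of rank $r$ on $\Xb$ such that $c_1(\cU)=K_X$, $H^\bullet(\cU)=0$ and $\mathrm{Ext}^\bullet(\cU,\cU)=\kb$. Its dual $\cE=\cU^\vee$ is globally generated, has no higher cohomology, and satisfies $h^0(\cE)=r+s$.
\end{theorem}

By uniqueness, the isomorphism class of $\cE$ is Galois invariant. The pair $(r,r+s)$ is one of $(2,5)$, $(2,6)$, $(3,6)$, $(2,7)$, $(3,7)$, so $\cE$ is defined over $k$ by Lemma~\ref{lem:descent}. Let $\pi\colon Y\to X$ be the bundle of rank one quotients of $\cE$. It has dimension $r+2$, and its tautological line bundle $L$ is globally generated.

\begin{proposition}\label{prop:genusdrop}
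We have $\omega_Y\cong L^{-r}$ and $(L^{r+2})=2s-4$.
\end{proposition}
\begin{proof}
Since $\det\cE\cong\omega_X^{-1}$, we have $\omega_Y\cong L^{-r}\otimes\pi^*(\omega_X\otimes\det\cE)\cong L^{-r}$.

Let $P(t)=\chi(Y,L^t)$. Pushing forward to $X$ shows that $P(t)=0$ for integers $-r<t<0$, that $P(0)=\chi(\cO_X)=1$, and that $P(1)=\chi(\cE)=r+s$. Serre duality gives $P(-r-t)=(-1)^{r}P(t)$. The quotient of $P(t)$ by $(t+1)\cdots(t+r-1)$ is therefore a polynomial of degree at most three which changes sign under $t\mapsto -r-t$. Hence
\[
P(t)=(t+1)\cdots(t+r-1)\,(2t+r)\,\bigl(a\,t(t+r)+b\bigr)
\]
for some $a,b\in\QQ$. From $P(0)=1$ we get $b=1/r!$, and then $P(1)=(r+2)!\,a+r+2$, so that $(r+2)!\,a=s-2$. The coefficient of $t^{r+2}$ in $P$ is $2a$, and it equals $(L^{r+2})/(r+2)!$.
\end{proof}

As $s\in\{3,4,5\}$, Corollary~\ref{cor:sections} applies to $(Y,L)$, whose curve sections have genus $s-1$. Thus $Y$ is $(2,3)$-unirational, and so is $X$.

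\subsection{Genus seven}\label{sub:seven}
Since $7$ is prime, no bundle as above is available. We prove the following stronger statement directly.

\begin{theorem}\label{thm:seven}
Let $X$ be a prime Fano threefold of genus $7$ over any field $k$ of characteristic zero. Then $k(X)$ embeds over $k$ in an extension of $k(t_1,\dots,t_6)$ of degree at most two. In particular the points of degree at most two are Zariski dense in $X$.
\end{theorem}

We begin by recalling the geometry of the spinor tenfold over $\kb$, for which we refer to \cite{Muk95,IM,Kuz18}.

\begin{setup}\label{setup:spinor}
Let $V$ be a ten-dimensional space with a nondegenerate quadratic form, which we use to identify $V$ with $V^\vee$, and let $Q\subset\PP(V)$ be its quadric. Here $\PP(-)$ denotes the space of lines. The variety $\OG(5,V)$ of maximal isotropic subspaces has two components $\Sigma^\pm\subset\PP(S^\pm)$, each of dimension ten, where $S^+$ and $S^-$ are mutually dual spaces of dimension sixteen. We write $U_x\subset V$ for the subspace corresponding to $x\in\Sigma^\pm$.
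\begin{enumerate}
\item The variety $\Sigma^\pm$ is arithmetically Cohen--Macaulay, and its ideal is generated by a space of quadrics isomorphic to $V$. The evaluation map from $V$ to the twisted conormal bundle $N^\vee(2)$ has kernel $U_x$ at the point $x$.
\item For $v\in Q$, the set $Q_v^\pm=\{x\in\Sigma^\pm\mid v\in\PP(U_x)\}$ is a smooth quadric hypersurface in a linear space $\PP(S_v^\pm)\cong\PP^7$, and $\Sigma^\pm\cap\PP(S^\pm_v)=Q^\pm_v$. The spaces $S_v^+$ and $S_v^-$ are each other's annihilators.
\item The quadrics in (1) define a morphism $\gamma^\pm\colon\PP(S^\pm)\setminus\Sigma^\pm\to Q$, whose fiber over $v$ is $\PP(S_v^\pm)\setminus Q_v^\pm$.
\item The varieties $\Sigma^+$ and $\Sigma^-$ are projectively dual.
\item If $x\ne x'$ are points of $\Sigma^+$ and the line joining them is not contained in $\Sigma^+$, then $U_x\cap U_{x'}$ has dimension one.
\end{enumerate}
By Mukai's theorem \cite{Muk89,BKM2}, there is a seven-dimensional subspace $A\subset S^-$ such that the anticanonical model of $\Xb$ is the transverse intersection $\Sigma^+\cap\PP(A^\perp)$.
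\end{setup}

Our construction rests on a piece of linear algebra. The space $A^\perp\cap S_v^+$ is the annihilator of $A+S_v^-$, and so for every $v\in Q$ we have
\begin{equation}\label{eq:jump}
\dim(A^\perp\cap S_v^+)=1+\dim(A\cap S_v^-).
\end{equation}
If we choose $a\in\PP(A)\setminus\Sigma^-$ and put $v=\gamma^-(a)$, then $\PP(A^\perp\cap S^+_v)$ contains a line, and this line meets the quadric $Q_v^+$ in points of $\Xb$. We must check that the construction is defined over $k$ and that the resulting points sweep out $X$.

\begin{lemma}\label{lem:spindescent}
The spaces $V$, $S^\pm$ and $A$ have $k$-structures for which $Q$, $\Sigma^\pm$, $\gamma^\pm$ and the embedding of $X$ in $\Sigma^+$ are defined over $k$.
\end{lemma}
\begin{proof}
By (1) and transversality, restriction identifies $V$ with the space of quadrics containing $\Xb\subset\PP^8$, and identifies the conormal bundle of $\Sigma^+$ along $\Xb$ with that of $\Xb$. Thus $H^0(\PP^8_k,\cI_X(2))$ is a $k$-structure on $V$, for which the morphism $x\mapsto U_x$ from $X$ to the Grassmannian is defined over $k$.

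Next we show that $Q$ is defined over $k$. The union of the spaces $\PP(U_x)$ for $x\in\Xb$ has dimension at most seven, so a general $v\in Q$ lies outside it. For such $v$, the space $\PP(A^\perp\cap S_v^+)$ is disjoint from $\Sigma^+$, and it is nonempty by \eqref{eq:jump}. Hence $v$ is in the image of $\gamma^+|_{\PP(A^\perp)}$. This is the map $\PP^8\dashrightarrow\PP(V^\vee)$ given by the quadrics containing $X$, so the quadric in $\PP(V^\vee)$ is defined over $k$, and so is its dual in $\PP(V)$.

It follows that $\OG(5,V)$ is defined over $k$. Its component $\Sigma^+$ is also defined over $k$, since it contains the image of $X$. The ample generator of the geometric Picard group of $\Sigma^+$ is Galois invariant, and embeds $\Sigma^+$ in a Severi--Brauer variety. In it the linear span of $X$ is the anticanonical space $\PP^8_k$, which has a rational point. The Severi--Brauer variety is therefore split, and we obtain $k$-structures on $S^+$, $S^-$ and $A$. Finally, $\Sigma^-$ and $\gamma^\pm$ are Galois equivariant by their descriptions in (2), (3) and (4).
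\end{proof}

The intersection $\PP(A)\cap\Sigma^-$ is known to be a smooth curve of genus seven \cite{IM}. We only need its dimension.

\begin{lemma}\label{lem:dualcurve}
We have $\dim(\PP(A)\cap\Sigma^-)\le1$.
\end{lemma}
\begin{proof}
Suppose that $a$ lies on a component of dimension at least two. Let $T\subset S^-$ be the eleven-dimensional affine tangent space to $\Sigma^-$ at $a$. Then $\dim(A\cap T)\ge3$, so $\dim(A+T)\le15$, and there is a point $x\in\PP(S^+)$ annihilating both $A$ and $T$. By (4) and biduality, $x$ lies on $\Sigma^+$ and the hyperplane $a^\perp$ is tangent to $\Sigma^+$ at $x$. Thus $x\in\Xb$, and the intersection defining $\Xb$ is not transverse at $x$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:seven}]
Let $B=\PP(A)\setminus\Sigma^-$, which is a dense open subset of $\PP^6_k$, and consider the incidence variety
\[
I=\{(x,a)\in X\times B\mid \gamma^-(a)\in\PP(U_x)\}.
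\]
It is defined over $k$ by Lemma~\ref{lem:spindescent}, and it is proper over $B$. For a geometric point $a$ of $B$, put $v=\gamma^-(a)$ and $j=\dim(A\cap S_v^-)\ge1$. By \eqref{eq:jump}, the fiber
\[
I_a=\Xb\cap Q_v^+=Q_v^+\cap\PP(A^\perp\cap S_v^+)
\]
is the zero locus of a quadratic form on $\PP^j$. Let $B'\subset B$ be the open subset over which the fibers are finite. Over $B'$ we have $j=1$, and each fiber has at most two points. We claim that $I|_{B'}$ has a component of dimension at least six which dominates $X$.

Fix a general point $x\in\Xb$. Rational curves of degree at most two through $x$ are free \cite[II.3]{Kol}. Hence no line of $\Xb$ passes through $x$, and the smooth conics through $x$ have trivial normal bundle, so there are finitely many of them. Consider the closed irreducible variety
\[
R_x=\bigcup_{v\in\PP(U_x)}\PP(S_v^-)\subset\PP(S^-).
\]
By (3) the spaces in this union are pairwise disjoint away from $\Sigma^-$, so $\dim R_x=4+7=11$. For $v\in\PP(U_x)$ we have $x\in\PP(S_v^+)$, so $R_x$ lies in the hyperplane $\PP(x^\perp)\cong\PP^{14}$. The same is true of $\PP(A)$, and therefore
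\[
\dim(R_x\cap\PP(A))\ge11+6-14=3.
\]
The fiber of $I$ over $x$ is $I_x=R_x\cap B$, and by Lemma~\ref{lem:dualcurve} it has dimension at least three.

Now let $a\in I_x\setminus B'$. Then $I_a$ is a quadric or linear space of positive dimension which contains $x$ but contains no line through $x$. So $I_a$ is a smooth conic and $j=2$. If $x'$ is another point of this conic, then the line through $x$ and $x'$ does not lie on $\Sigma^+$, as otherwise it would lie on $\Xb$. By (5), the conic thus determines $v$, namely $v=\PP(U_x\cap U_{x'})$. In turn $a$ lies on the line $\PP(A\cap S_v^-)$. We conclude that $I_x\setminus B'$ is contained in finitely many lines. Hence $\dim(I_x\cap B')\ge3$, which proves the claim.

Let $Z$ be a $k$-irreducible component of $I|_{B'}$ as in the claim, with its reduced structure. It is finite over the six-dimensional variety $B'$, so it dominates $B'$, and it does so with degree at most two. The inclusion $k(X)\subset k(Z)$ is the required embedding. The fibers of $Z$ over the $k$-points of $B'$ map to a dense set of points of degree at most two on $X$.
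\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\begin{remark}
Kuznetsov and Prokhorov proved that a prime Fano threefold of genus seven is rational as soon as it has a rational point \cite{KP}. By Theorem~\ref{thm:seven}, every such threefold therefore becomes rational over an extension of degree at most two.
\end{remark}

\begin{remark}\label{rmk:sharp}
Both kinds of radicals are needed in Theorem~\ref{thm:main}, even to find one point. Over $\CC((a))((b))((c))$, consider the diagonal quadric in $\PP^4$ with coefficients $1,a,b,ab,c$, and the diagonal cubic with coefficients $1,a,a^2,b,ab$. Let $p\in\{2,3\}$ be the degree of the hypersurface. Over an extension of degree prime to $p$, the five coefficients still have distinct classes modulo $p$ in the value group of the natural rank three valuation. Thus the hypersurface has no point over such an extension.
\end{remark}

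\begin{corollary}\label{cor:coindex}
A Fano variety $X$ of dimension $n\ge3$ and index $i\ge n-2$ is solvably unirational.
\end{corollary}
\begin{proof}
We induct on $n$, the case $n=3$ being Theorem~\ref{thm:main}. We may assume that $k=k^{\solv}$. By the Merkurjev--Suslin theorem \cite{MS}, $\Br k$ is generated by cyclic algebras, and so it vanishes. The class $H$ with $-K_X=iH$ is therefore defined over $k$. We have $h^0(H)\ge2$, and a general member of $|H|$ is smooth; see \cite[Chapter 3]{IP} for $i\ge n-1$ and \cite{Mel} for $i=n-2$. For $n\ge4$, the generic member of a general pencil in $|H|$ is thus a Fano variety over $k(t)$ of dimension $n-1$ and index at least $i-1$, to which the induction hypothesis applies.
\end{proof}

\section{Rationally connected threefolds}\label{sec:rc}

The minimal model program can end with a singular Fano threefold, so Theorem~\ref{thm:main} does not cover all rationally connected threefolds. Here we record how far it goes. We first find points on singular Fano threefolds, and then lift them to a resolution.

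\begin{proposition}\label{prop:terminal}
Let $Y$ be a terminal Fano threefold over a $(2,3)$-closed field $K$, and suppose that $Y(K)=\emptyset$. Then $\overline{Y}$ has between $5$ and $15$ non-Gorenstein points, each of index at most $4$.
\end{proposition}
\begin{proof}
Suppose first that $Y$ is Gorenstein. By Namikawa's theorem \cite{Nam}, $\overline Y$ is smoothable and its deformations are unobstructed. Embed $Y$ by a large multiple of $-K_Y$. Since $H^2(\cO_Y)=0$ and $H^1(\cO_Y(1))=0$, the Hilbert scheme is smooth at the $K$-point $[Y]$, and the component through this point generically parametrizes smooth Fano threefolds. A general formal arc through $[Y]$ gives a projective flat family over $K[[t]]$ with special fiber $Y$ and smooth Fano generic fiber.

By Theorem~\ref{thm:main}, the generic fiber has a point over a field $F$ obtained from $K((t))$ by finitely many extensions of degree at most three. The residue field of $F$ is obtained from $K$ in the same way, so it equals $K$. The point specializes to a $K$-point of $Y$, contrary to our assumption.

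Hence $Y$ is not Gorenstein. Each of its closed points has degree at least five, so if $\overline Y$ has a point of index $r>1$, then it has at least five of them. Reid's Riemann--Roch formula \cite{Reid} reads
\[
24=-K_Y\cdot c_2(Y)+\sum_\ell\Bigl(r_\ell-\frac1{r_\ell}\Bigr),
\]
where the sum runs over the basket of $\overline Y$, and each point of index $r$ contributes at least one term with $r_\ell=r$. We have $-K_Y\cdot c_2(Y)>0$ for terminal Fano threefolds by \cite{IJL}. Every term of the sum is at least $3/2$, so there are at most $15$ non-Gorenstein points. Finally, $5(r-1/r)<24$ forces $r\le4$.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $Y$ be a projective terminal threefold over a $(2,3)$-closed field $K$, and let $X$ be a smooth projective variety birational to $Y$. If $Y(K)\ne\emptyset$, then $X(K)\neq\emptyset$.
\end{lemma}
\begin{proof}
Choose a projective resolution $\widetilde Y\to Y$ which also maps to $X$. By a theorem of Hogadi and Xu \cite{HX}, the fiber of a resolution of a klt variety over a rational point contains a geometrically irreducible, rationally connected subvariety defined over the ground field. In our case this subvariety has dimension at most two, so it is a point, a geometrically rational curve, or a geometrically rational surface. It has a $K$-point by Propositions~\ref{prop:curves} and~\ref{prop:surfaces} and Lemma~\ref{lem:dense}.
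\end{proof}

\begin{theorem}\label{thm:rc}
Let $X$ be a smooth projective rationally connected threefold over $k$ with $X(k^c)=\emptyset$. Then $X_{k^c}$ is birational to a terminal Fano threefold. Moreover, every terminal Fano threefold birational to $X_{k^c}$ has between $5$ and $15$ non-Gorenstein geometric points, each of index at most $4$.
\end{theorem}
\begin{proof}
The minimal model program over $k^c$ produces a terminal Mori fiber space $Y\to B$ birational to $X_{k^c}$, and $B$ is rationally connected. If $\dim B>0$, then the base and the generic fiber are geometrically rational of dimension at most two. By Propositions~\ref{prop:curves} and~\ref{prop:surfaces}, $X$ would then be $(2,3)$-unirational, contradicting Lemma~\ref{lem:dense}. So $B$ is a point and $Y$ is a terminal Fano threefold. The second statement follows from Lemma~\ref{lem:lift} and Proposition~\ref{prop:terminal}.
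\end{proof}

We do not know whether the remaining terminal Fano threefolds always have solvable points.

\section{From parametrizations to resolvents}\label{sec:resolvents}

Klein showed that an equation with group $A_5$ reduces to one parameter once an accessory square root is adjoined. Theorem~\ref{thm:main} gives statements of the same kind with three parameters. For a finite group $G$ and a field $F\supset\CC$, we say that a $G$-torsor over $F$ \emph{reduces to $d$ parameters} if it descends to a subfield of transcendence degree at most $d$ over $\CC$.

\begin{corollary}
Let $G$ be a finite group acting faithfully on a smooth complex Fano threefold $X$, and let $T$ be a $G$-torsor over a field $F\supset\CC$. Then there is a finite extension $F'\subset F^c$ of $F$ over which $T$ reduces to three parameters. If $X$ is prime of genus seven, we can take $[F':F]\le2$.
\end{corollary}
\begin{proof}
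Let $U\subset X$ be the dense open subset on which $G$ acts freely. The twist $X_T=(X\times T)/G$ is a smooth Fano threefold over $F$, and it contains $U_T=(U\times T)/G$ as a dense open subset. By Theorem~\ref{thm:main}, or by Theorem~\ref{thm:seven} in genus seven, $U_T$ has a point over a field $F'$ as in the statement. Such a point is a $G$-equivariant morphism $T_{F'}\to U$. Hence $T_{F'}$ is pulled back from the torsor $U\to U/G$, and so it descends to the residue field of a point of the threefold $U/G$.
\end{proof}

The group $\SL_2(\mathbb{F}_8)$ acts faithfully on a prime Fano threefold of genus seven \cite{Pro12}, so its torsors reduce to three parameters after one square root. This square root cannot be omitted, since by Beauville's classification \cite{Bea} the essential dimension of $\SL_2(\mathbb{F}_8)$ is at least four.

\end{document}
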